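# On the binding of excess electrons by a large solid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a piece of matter with $M$ fixed nuclei of total charge $Z$, described by the many-electron Schrödinger operator with Coulomb forces. By Zhislin's theorem it binds $N$ electrons if $N<Z+1$. For $N\ge Z+1$ no Coulomb tail attracts the last electron, and binding can fail, as it does for the helium atom. We prove that it never fails for a large solid. If the nuclei fill a convex body of size $L\sim M^{1/3}$, periodically or not, then the ground state energies satisfy $E_N-E_{N+1}\ge c-(N-Z)_+/L$ for all $N$, with $c>0$ independent of $L$. Thus the electron affinity is bounded away from zero, and at least $cL$ excess electrons are bound. For clusters of arbitrary shape we prove that one excess electron is bound if $M\ge CL^{8/3}$. We assume nothing about spectral gaps, the multiplicity of the ground state or the dielectric properties of the material.

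## 1. Introduction

A charge in front of a neutral body polarizes the body and is attracted by its own image. This force can trap an electron at the surface even when the material repels electrons at short distances. The best known example is the surface of condensed helium [5]. In the physics literature such states are obtained by assigning a dielectric constant to the body and solving a one-particle problem. It is natural to ask whether they follow from the Schrödinger equation for all the electrons.

This is part of the question of how many electrons a given set of nuclei can bind; see the surveys [8, 16]. In 1960 G. M. Zhislin proved binding for $N<Z+1$ [21]. Most later work concerns upper bounds. M. B. Ruskai [19] and I. M. Sigal [20] showed that the number of bound electrons is finite, and E. H. Lieb proved $N<2Z+M$ [10]. For atoms, asymptotic neutrality was established in [12], and Lieb's bound was improved by P. T. Nam [15]. A recent preprint of OpenAI gives $N\le Z+CM$ [18].

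Much less is known about lower bounds beyond Zhislin's. H. Bethe showed that $\mathrm H^-$ is bound [3]. Negative ions also exist for large bosonic atoms [2] and in a constant magnetic field [1], and a sufficiently strong permanent dipole binds an electron [6]. On the other hand, H. Liang recently proved that $\mathrm{He}^-$ is not bound [9], so Zhislin's range cannot be enlarged for all systems. To our knowledge it has been open whether every large solid binds even one excess electron.

In this article we answer this question affirmatively, and we show that the number of excess electrons is at least proportional to the linear size of the sample. There are two difficulties.

* The energy to be gained is of order one, while the total energy is of order $M$. The trial state must therefore be built from the exact ground state, about which little is known. There need not be a spectral gap uniform in $M$, so perturbation theory is not available.
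* The new electron has to respect the Pauli principle with respect to all the others.

We resolve both with an inequality that replaces the new electron by a classical point charge. At distance $z$ from the body this replacement costs at most $Cz^{-4/3}$. We then deform the ground state to polarize the body, and gain an image energy $c/z$. A large but fixed $z$ gives the result.

Section 2 contains the model and the results. In Section 3 we prove inequalities for adding and removing an electron, and deduce local bounds on ground states that are uniform in the size of the system. Section 4 treats the image attraction. In Section 5 we show that there are enough electrons below the surface to be polarized. Section 6 completes the proofs.

## 2. Modeling of the problem and main results

### 2.1. The Hamiltonian

Let nuclei of charges $Z_1,\dots,Z_M$ be fixed at $R_1,\dots,R_M\in\mathbb R^3$, and let $Z=\sum_k Z_k$. In suitable units the Hamiltonian of $N$ electrons is
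$$
H_N=\sum_{i=1}^N\big(-\Delta_i-V(x_i)\big)+\sum_{i<j}\frac1{|x_i-x_j|},\qquad V(x)=\sum_{k=1}^M\frac{Z_k}{|x-R_k|}.
$$
It acts on $\bigwedge^N L^2(\mathbb R^3;\mathbb C^2)$, with form domain $H^1$. The nuclear repulsion does not depend on $N$ and is omitted. We put $E_N=\inf\sigma(H_N)$ and $E_0=0$.

By the HVZ theorem [4], $E_N\le E_{N-1}$, and $H_N$ has a ground state if the inequality is strict. In that case we say that $N$ electrons are *bound*. Zhislin's theorem [21] states that this is so for $1\le N<Z+1$.

### 2.2. Assumptions on the nuclei

We fix $Z_*\ge1$ and $\delta,D,\theta>0$.

**(A1)** $1\le Z_k\le Z_*$, and $|R_k-R_l|\ge\delta$ for $k\ne l$.

**(A2)** The nuclei lie in an open convex set $\Omega$ with $B(0,\theta L)\subset\Omega\subset B(0,L)$. Every ball of radius $D$ contained in $\Omega$ contains a nucleus.

These assumptions cover a cube or a ball cut out of any crystal, as well as alloys and amorphous solids. For large $L$ they imply that $M$ is comparable to $L^3$.

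### 2.3. The main results

**Theorem 2.1.** *Assume (A1) and (A2). There are $c,L_0>0$, depending only on $Z_*,\delta,D,\theta$, such that for $L\ge L_0$ and every $N\ge0$*
$$
E_N-E_{N+1}\ \ge\ c-\frac{(N-Z)_+}{L}.\tag{2.1}
$$
*In particular, $N$ electrons are bound for all $1\le N<Z+1+cL$.*

Without any assumption on the shape we still obtain one excess electron.

**Theorem 2.2.** *Assume (A1), and let the nuclei lie in $B(0,L)$ with $L\ge1$. There are $c,C>0$, depending only on $Z_*,\delta$, such that $M\ge CL^{8/3}$ implies*
$$
E_N-E_{N+1}\ge cML^{-4}\qquad\text{for all }0\le N\le Z .
$$
*In particular, if $Z$ is an integer, then $Z+1$ electrons are bound.*

**Remark 2.3.** Theorem 2.1 applies to a helium crystal with any fixed lattice spacing. Such a crystal binds at least $c'M^{1/3}$ excess electrons, although a single one of its atoms binds none.

**Remark 2.4.** The last term in (2.1) has the size of the charging energy of a body with capacity of order $L$. Electrostatics therefore suggests that $L$ is the true order of the maximal excess charge. We prove only the lower bound. The existence of negative ions of single heavy atoms is a different problem, which we do not address.

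**Remark 2.5.** Several ingredients are classical. Lemma 3.2 is the multiplier argument of [10] with a general weight. Smearing a charge up to its nearest neighbour goes back to L. Onsager [17]. Averaging over directions and applying Newton's theorem, in order to obtain attraction without knowing the ground state, is an idea of E. H. Lieb and W. Thirring [13]. We apply it to local deformations instead of rigid rotations. We use nothing from [9] or [18].

## 3. Basic properties of ground states

We use *Newton's theorem* [11, Theorem 9.7] repeatedly: the average of $|x-y|^{-1}$ over the sphere $|y|=r$ equals $1/\max(|x|,r)$.

In Sections 3–5, $N\ge1$ and $\Psi$ is a normalized ground state of $H_N$. We write
$$
A=E_N-E_{N+1}\ge0,\qquad\text{and we assume that }A\le1 .
$$
For $A>1$ there will be nothing to prove. In Sections 3 and 4 only (A1) is used, and the constants $c,C>0$ depend only on $Z_*$ and $\delta$. No constant depends on $N$, $M$, $L$ or $\Psi$.

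We regard $X=(x_1,\dots,x_N)$ as a random configuration with law $|\Psi|^2$, summed over the spins. The expectation is $\mathbb E$, and $\|f\|_p=(\mathbb E|f|^p)^{1/p}$. The number of electrons in $B(x,r)$ is $n(x,r)$. The density $\rho$ and the kinetic energy density $\tau$ are defined by
$$
\int f\rho=\mathbb E\sum_i f(x_i),\qquad \int f\tau=\sum_i\int f(x_i)|\nabla_i\Psi|^2 .
$$
Finally, let
$$
\Phi(y)=\sum_{i=1}^N\frac1{|y-x_i|}-V(y),\qquad \Phi_i=\sum_{j\ne i}\frac1{|x_i-x_j|}-V(x_i),
$$
and let $s(y)$ be the distance from $y$ to the nearest electron or nucleus. These quantities depend on $X$.

### 3.1. Adding and removing an electron

For every real bounded Lipschitz function $G(X)$, symmetric or not, the eigenvalue equation gives
$$
\langle G\Psi,(H_N-E_N)G\Psi\rangle=\mathbb E|\nabla G|^2 .\tag{3.1}
$$

**Lemma 3.1.** *There is a universal constant $C_0$ such that, for every normalized antisymmetric $N$-electron function $\Theta\in H^1$ and every $y\notin\{R_1,\dots,R_M\}$,*
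$$
E_{N+1}\le\langle\Theta,H_N\Theta\rangle+\int\big(\Phi(y)+C_0s(y)^{-2}\big)|\Theta|^2 .\tag{3.2}
$$

*Proof.* Choose smooth functions $j_k$ on $(0,\infty)$, $k\in\mathbb Z$, with
$$
\operatorname{supp}j_k\subset[2^k,2^{k+2}],\qquad\sum_k j_k^2=1,\qquad\sum_k j_k'(s)^2\le Cs^{-2}.
$$
As a function of $X$, $s(y)$ is symmetric and $1$-Lipschitz. Put $\Theta_k=j_k(s(y))\Theta$. The IMS localization formula [4] gives
$$
\sum_k\langle\Theta_k,H_N\Theta_k\rangle\le\langle\Theta,H_N\Theta\rangle+C\int s(y)^{-2}|\Theta|^2 .
$$
All sums converge by Hardy's inequality.

Let $\varphi_k$ be the normalized Dirichlet ground state of $B(y,2^k)$, with spin up. On the support of $\Theta_k$ this ball contains no particle. Hence the $N+1$ terms of the antisymmetrized product $\Theta_k\wedge\varphi_k$ have disjoint supports, up to null sets. Since $\varphi_k$ is radial about $y$, Newton's theorem shows that its interaction with all other particles is $\Phi(y)$. The variational principle yields
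$$
E_{N+1}\|\Theta_k\|^2\le\langle\Theta_k,H_N\Theta_k\rangle+\int\big(\Phi(y)+\pi^24^{-k}\big)|\Theta_k|^2 .
$$
On the support of $\Theta_k$ we have $4^{-k}\le16s(y)^{-2}$. Summing over $k$ proves (3.2). ∎

Taking $\Theta$ proportional to $G\Psi$, with $G$ symmetric, we obtain from (3.1)
$$
0\le\mathbb E\big[G^2\big(\Phi(y)+A+C_0s(y)^{-2}\big)\big]+\mathbb E|\nabla G|^2 .\tag{3.3}
$$

**Lemma 3.2.** *Let $G_i(X)$ be real, bounded, Lipschitz, and symmetric in the variables other than $x_i$. Then*
$$
\int|\nabla_i(G_i\Psi)|^2+\mathbb E[G_i^2\Phi_i]\le\mathbb E|\nabla G_i|^2 .\tag{3.4}
$$

*Proof.* Write $H_N=-\Delta_i+\Phi_i+H_{N-1}$, where $H_{N-1}$ acts on the other electrons. The function $G_i\Psi$ is antisymmetric in those electrons, so we may use $H_{N-1}\ge E_{N-1}\ge E_N$ in (3.1). ∎

### 3.2. Local bounds

Fix a smooth radial probability density $\eta$, supported in $B(0,1)$, with $\eta\ge c$ on $B(0,\frac12)$ and $\int\eta(x)|x|^{-1}dx\le2$. A smooth approximation of the uniform density has these properties. Let $\eta_r=r^{-3}\eta(\cdot/r)$, and define the random potentials
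$$
W=\eta*\Phi,\qquad U=\eta*W .
$$
They are bounded and Lipschitz in all variables. Moreover,
$$
|\nabla_XW(x)|^2+|\nabla_XU(x)|^2\le\Gamma(x):=C\sum_i(1+|x-x_i|)^{-4}.\tag{3.5}
$$
We write $f_\pm=\max(\pm f,0)$.

**Proposition 3.3.** *For all $x\in\mathbb R^3$,*
$$
\|n(x,1)\|_4+\|W_-(x)\|_4+\int_{B(x,1)}\tau\le C,\tag{3.6}
$$
$$
\mathbb E\big[n(x,2)\,U_+(x)^3\big]\le C.\tag{3.7}
$$
*If $z\ge1$ and $B(x,z)$ contains no nucleus, then*
$$
\mathbb E\,n(x,z/2)\le Cz.\tag{3.8}
$$

*Proof.* Let $a=\sup_x\|n(x,1)\|_4$ and $b=\sup_x\|W_-(x)\|_4$. Both are finite. Covering by unit balls gives $\|\Gamma(x)\|_4\le Ca$, and $\|n(x,r)\|_4\le Cr^3a$ for $r\ge1$.

*Step 1: a bound on $b$.* For every $\sigma>0$,
$$
s(y)^{-2}\le\sigma^{-2}+\sum_p|y-p|^{-2}\,\mathbf 1(|y-p|<\sigma),\tag{3.9}
$$
where $p$ runs over all electrons and nuclei. With $\sigma=(1+n(x,2))^{-1/3}$ and (A1), this gives
$$
(\eta*s^{-2})(x)\le C(1+n(x,2))^{2/3}.
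$$
We take $G=W_-(x)^{3/2}$ in (3.3) and integrate against $\eta(x-y)\,dy$. Since $A\le1$,
$$
\mathbb E\,W_-(x)^4\le C\,\mathbb E\big[W_-(x)^3(1+n(x,2))^{2/3}\big]+C\,\mathbb E\big[W_-(x)\Gamma(x)\big].
$$
By Hölder's inequality, $b^4\le Cb^3(1+a)^{2/3}+Cba$. Therefore
$$
b\le C(1+a)^{2/3}.\tag{3.10}
$$

*Step 2: splitting the potential.* For $r\ge1$ let $v_r=\eta_r*\eta*|\cdot|^{-1}$ and $Y_r=|\cdot|^{-1}-v_r$. By Newton's theorem, $v_r\le2/r$, $Y_r\ge0$, and $Y_r$ vanishes outside $B(0,r+1)$. In particular, $Y_r\ge2/r$ on $B(0,r/4)$. With $V_r=\sum_kZ_kY_r(\cdot-R_k)$ we have the identity
$$
\Phi_i+V_r(x_i)=(\eta_r*W)(x_i)-v_r(0)+\sum_{j\ne i}Y_r(x_i-x_j).\tag{3.11}
$$
On $B(x,r)$,
$$
\eta_r*W_-\le\Xi:=Cr^{-3}\int_{B(x,2r)}W_-,\qquad\text{and}\qquad\|\Xi\|_4\le Cb .
$$

We consider two cases.

1. $r=16$. By (A1), $V_{16}$ is uniformly locally in $L^2$, so $V_{16}\le-\frac12\Delta+C$ as quadratic forms.
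2. $r\ge1$ and $B(x,3r)$ contains no nucleus. Then $V_r=0$ on $B(x,r)$.

In both cases, if $G_i$ vanishes for $x_i\notin B(x,r)$, Lemma 3.2 implies
$$
\tfrac12\int|\nabla_i(G_i\Psi)|^2+\mathbb E\big[G_i^2\big(\Phi_i+V_r(x_i)-C\big)\big]\le\mathbb E|\nabla G_i|^2 .\tag{3.12}
$$

*Step 3: the number of electrons.* Let $0\le\chi\le1$ be smooth, supported in $B(x,r/8)$, equal to $1$ on $B(x,r/16)$, and such that $|\nabla\chi|\le C/r$. Put $n_\chi=\sum_i\chi(x_i)^2$. From (3.11),
$$
\sum_i\chi(x_i)^2\big(\Phi_i+V_r(x_i)\big)\ge\frac2r\,n_\chi^2-(4+\Xi)\,n_\chi .\tag{3.13}
$$
Choose $G_i=\chi(x_i)n_\chi$. Then $\sum_i|\nabla G_i|^2\le Cr^{-2}n_\chi^2\,n(x,r)$. Summing (3.12) over $i$, we find
$$
\frac2r\,\mathbb E\,n_\chi^4\le\mathbb E\big[(C+\Xi)n_\chi^3\big]+Cr^{-2}\,\mathbb E\big[n_\chi^2\,n(x,r)\big].
$$
Hölder's inequality gives $\|n_\chi\|_4^2\le Cr(1+b)\|n_\chi\|_4+Cr^2a$. Hence
$$
\|n(x,r/16)\|_4\le Cr\big(1+b+\sqrt a\big).\tag{3.14}
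$$

For $r=16$, (3.10) and (3.14) yield $a\le C(1+a)^{2/3}$. Thus $a\le C$ and $b\le C$. Using (3.12) and (3.13) once more, with $r=16$ and $G_i=\chi(x_i)$, we obtain the bound on $\tau$. This proves (3.6).

For $z\ge6$, cover $B(x,z/2)$ by a bounded number of balls of radius $r/16$ centered in it, where $r=z/6$. Each center is in case 2, so (3.14) gives (3.8). For $z<6$, (3.8) follows from (3.6).

*Step 4: proof of (3.7).* Let $r=16$. Now take $\chi=\xi^3$, where $0\le\xi\le1$ is a smooth cutoff supported in $B(x,3)$ and equal to $1$ on $B(x,2)$. Then $|\nabla\chi|^2\le C\chi^{4/3}$. For $x_i\in B(x,3)$ we have $\eta_{16}(x_i-\cdot)\ge c\,\eta(x-\cdot)$, and therefore
$$
(\eta_{16}*W)(x_i)\ge c\,(\eta*W_+)(x)-\Xi\ge c\,U_+(x)-\Xi .
$$
Write $\chi_i=\chi(x_i)$ and $U_+=U_+(x)$, and take $G_i=\chi_iU_+$ in (3.12). With (3.5) and (3.11) we get
$$
\mathbb E\sum_i\chi_i^2U_+^3\le C\,\mathbb E\sum_i\Big(\chi_i^2U_+^2(1+\Xi)+\chi_i^{4/3}U_+^2+\chi_i^2\Gamma(x)\Big).
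$$
Young's inequality lets us absorb the factors $U_+^2$ into the left side. What remains on the right is at most $C\,\mathbb E[n(x,3)(1+\Xi^3+\Gamma(x))]$. This is bounded by Hölder's inequality and (3.6). ∎

## 4. The image attraction

Let
$$
u=\mathbb E\,\Phi=\rho*|\cdot|^{-1}-V
$$
be the mean potential energy of a test electron. It is continuous and superharmonic away from the nuclei.

We polarize the system by moving electrons. Let $g\in C_c^\infty(\mathbb R^3)$ and $t$ satisfy
$$
0\le g\le1,\qquad g(R_k)=0\ \text{ for all }k,\qquad0\le t\le1,\qquad t\,\|\nabla g\|_\infty\le\tfrac12 .\tag{4.1}
$$
For $e\in S^2$, the map $F_e(w)=w+tg(w)e$ is a diffeomorphism of $\mathbb R^3$ with Jacobian $J_e=1+t\,e\cdot\nabla g$. It is the identity outside $\operatorname{supp}g$, and hence maps $\operatorname{supp}g$ onto itself. We define a normalized antisymmetric function $\Theta_e\in H^1$ by
$$
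\Theta_e\big(F_e(x_1),\dots,F_e(x_N)\big)=\Psi(X)\prod_iJ_e(x_i)^{-1/2},
$$
leaving the spins unchanged. Its excitation energy is $Q(e)=\langle\Theta_e,H_N\Theta_e\rangle-E_N\ge0$.

The next lemma shows that, on average over $e$, the deformation costs no Coulomb energy.

**Lemma 4.1.** *Let $K(g)=\int\big(|\nabla g|^2\tau+|\nabla^2g|^2\rho\big)$. Then the average of $Q$ over $S^2$ is at most $Ct^2K(g)$.*

*Proof.* After the change of variables, the Coulomb terms are expectations in $\Psi$ of
$$
\big|x_i-x_j+t(g(x_i)-g(x_j))e\big|^{-1}\qquad\text{and}\qquad\big|x_i-R_k+tg(x_i)e\big|^{-1}.
$$
By (4.1), $t|g(x_i)-g(x_j)|\le\frac12|x_i-x_j|$ and $tg(x_i)\le\frac12|x_i-R_k|$. By Newton's theorem, the averages over $e$ are exactly $|x_i-x_j|^{-1}$ and $|x_i-R_k|^{-1}$.

The kinetic energy is $\sum_i\int|P_i|^2$, where, with $g$ and $J_e$ evaluated at $x_i$,
$$
P_i=\Big(1-\frac{t\,\nabla g\,e^{T}}{J_e}\Big)\Big(\nabla_i\Psi-\frac{t\,(\nabla^2g)e}{2J_e}\,\Psi\Big).
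$$
Put $S_i=|\nabla g||\nabla_i\Psi|+|\nabla^2g||\Psi|$. Since $J_e\ge\frac12$,
$$
P_i=\nabla_i\Psi-t\Big(\nabla g\,(e\cdot\nabla_i\Psi)+\tfrac12\Psi\,(\nabla^2g)e\Big)+O\big(t^2|\nabla g|S_i\big).
$$
Consequently $|P_i|^2$ equals $|\nabla_i\Psi|^2$, plus a term linear in $e$, plus $O(t^2S_i^2)$. The linear term has average zero, and $\sum_i\int S_i^2\le2K(g)$. ∎

**Proposition 4.2.** *There are constants $C_1,c,C>0$ with the following property. Let $z\ge1$, and suppose that $B(x,z)$ contains no nucleus. Let $g,t$ satisfy (4.1), and suppose that for some $\nu\in S^2$*
$$
\operatorname{supp}g\subset B(x,10z)\cap\{w:(x-w)\cdot\nu\ge z\}.
$$
*Then*
$$
u(x)+A+C_1z^{-4/3}\ \ge\ \frac{c\,t}{z^2}\int g\rho-Ct^2K(g).\tag{4.2}
$$
*In particular, taking $g=0$, the left side is nonnegative.*

*Proof.* We apply Lemma 3.1 to $\Theta_e$ and average over $y\in B(x,z/4)$.

The deformation does not change the electrons in $B(x,z)$. By (3.9) with $\sigma=z^{2/3}/4$, and by (3.8), the average of $\int s(y)^{-2}|\Theta_e|^2$ is at most
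$$
\sigma^{-2}+C\sigma z^{-3}\,\mathbb E\,n(x,z/2)\le Cz^{-4/3}.
$$
The average of $u(y)$ is at most $u(x)$, by superharmonicity. The change of the potential caused by the deformation is harmonic in $B(x,z)$. Hence
$$
u(x)+A+C_1z^{-4/3}\ge\int\rho(w)\Big(\frac1{|w-x|}-\frac1{|F_e(w)-x|}\Big)dw-Q(e).\tag{4.3}
$$

Since $Q\ge0$, Lemma 4.1 provides an $e$ in the cap $|e+\nu|\le\frac1{20}$ with $Q(e)\le Ct^2K(g)$. For this $e$ and $w\in\operatorname{supp}g$ we have $(w-x)\cdot e\ge z/2$, so that
$$
|F_e(w)-x|^2\ge|w-x|^2+tzg(w).
$$
Both distances are at most $10z$. The bracket in (4.3) is therefore at least $tg(w)/(2000z^2)$, which proves (4.2). ∎

## 5. The potential and the density near the surface

We now assume (A2) as well, and constants may also depend on $D$ and $\theta$. They do not depend on $z$. We put
$$
q=\frac{(N-Z)_+}{L},\qquad\text{and we assume that }q\le1.
$$

Let $d$ be the signed distance to $\partial\Omega$, negative in $\Omega$. It is convex, hence subharmonic, and $|\nabla d|=1$ almost everywhere. The surface area of convex sets is monotone under inclusion. Thus the area of $\{d=\sigma\}$ is at most $CL^2$ for $\sigma\le L$, and at least $cL^2$ for $\sigma\ge-\theta L/2$. Through the coarea formula, this controls the volume of all the layers below.

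### 5.1. The potential outside

For $z\ge1$ let
$$
u_z=u+A+C_1z^{-4/3}.
$$
By Proposition 4.2, $u_z\ge0$ on $\{d\ge z\}$.

**Lemma 5.1.** *For $1\le z\le L/4$,*
$$
\int_{z<d<4z}u_z\le CL^2z\,\big(q+A+z^{-4/3}\big).\tag{5.1}
$$

*Proof.* Let $f\in C^{1,1}(\mathbb R)$ vanish on $(-\infty,z]$ and satisfy $f''=\mathbf 1_{(z,4z)}$. Then $0\le f'\le3z$. Let $\zeta\ge0$ be a smooth cutoff, equal to $1$ on $B(0,2L)$ and supported in $B(0,3L)$, with $|\nabla\zeta|\le C/L$ and $|\Delta\zeta|\le C/L^2$. Since $\Delta d\ge0$, the function $h=\zeta f(d)$ satisfies, in the sense of measures,
$$
\Delta h\ge\mathbf 1_{\{z<d<4z\}}-\frac{Cz}{L}\,\mathbf 1_{\{2L<|x|<3L\}} .
$$
Both sides are supported in $\{d\ge z\}$, where $u_z\ge0$. Moreover, $h\ge0$ and $u_z$ is superharmonic on $\{d>0\}$, so $\int u_z\Delta h\le0$. It follows that
$$
\int_{z<d<4z}u_z\le\frac{Cz}L\int_{2L<|x|<3L}u_z .
$$
By Newton's theorem, the average of $u$ over a sphere $|x|=R\ge L$ is at most $(N-Z)/R\le q$. This proves (5.1). ∎

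### 5.2. The density inside

To use (4.2), we must rule out that a thick layer below the surface is depleted of electrons.

**Lemma 5.2.** *There are $z_0\ge8$ and $c>0$ such that, for $z_0\le z\le\theta L/6$,*
$$
\int_{-3z<d<-1}\rho\ge cL^2z.\tag{5.2}
$$

*Proof.* *Step 1: an upper bound on the potential.* Let $\kappa=\eta*\eta$, which is supported in $B(0,2)$. Then
$$
-\Delta U=4\pi\Big(\sum_i\kappa(\cdot-x_i)-\sum_kZ_k\,\kappa(\cdot-R_k)\Big).\tag{5.3}
$$
By (3.6), $\mathbb E\,U_-\le C$ everywhere.

Put $\Lambda=7-d$, and define the Lipschitz function
$$
\psi(x)=\mathbb E\,\big(U(x)-\Lambda(x)\big)_+ .
$$
Since $\Lambda$ is concave, (5.3) gives $\Delta(U-\Lambda)\ge-Cn(\cdot,2)$. By Kato's inequality,
$$
\Delta(U-\Lambda)_+\ge-Cn(\cdot,2)\,\mathbf 1_{\{U\ge\Lambda\}}
$$
in the sense of distributions. Taking expectations and using (3.7), we obtain
$$
\Delta\psi\ge-C\Lambda^{-3}\qquad\text{on }\{d<6\}.\tag{5.4}
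$$

Let $f\in C^{1,1}(\mathbb R)$ vanish on $[5,\infty)$ and satisfy
$$
f''=\mathbf 1_{(4,5)}-\frac1{3z}\mathbf 1_{(-3z,0)} .
$$
Then $-1\le f'\le0$, and $0\le f(d)\le\Lambda$ on $\{d\le5\}$. Testing (5.4) with $f(d)$ gives
$$
-\int f'(d)\,\nabla\psi\cdot\nabla d\ge-C\int_{d<5}\Lambda^{-2}\ge-CL^2 .
$$
The left side equals
$$
\int\nabla\big(-f'(d)\psi\big)\cdot\nabla d+\int f''(d)\,\psi .
$$
The first integral is nonpositive, because $d$ is subharmonic and $-f'(d)\psi$ is nonnegative, Lipschitz and compactly supported. Hence
$$
\frac1{3z}\int_{-3z<d<0}\psi\le\int_{4<d<5}\psi+CL^2 .
$$

On $\{4<d<5\}$ we have $\psi\le\mathbb E\,U_+\le\kappa*u+C$. Lemma 5.1 with $z=2$ gives $\int_{2<d<8}u_+\le CL^2$. So the right side above is at most $CL^2$. Since $|\mathbb E\,U|\le\psi+\Lambda+C$ in $\Omega$, we conclude that
$$
\int_{-3z<d<0}|\mathbb E\,U|\le CL^2z^2 .\tag{5.5}
$$

*Step 2: approximate neutrality of the layer.* By mollifying an indicator function, choose a smooth $0\le\zeta\le1$ that equals $1$ on $\{-2z<d<-z\}$, vanishes outside $\{-\frac52z<d<-\frac12z\}$, and satisfies $|\Delta\zeta|\le Cz^{-2}$. We test the expectation of (5.3) with $\zeta$. By (5.5),
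$$
\int\rho\,(\kappa*\zeta)\ge\sum_kZ_k\,(\kappa*\zeta)(R_k)-CL^2 .
$$
For $z\ge8$, the left side is at most the integral in (5.2). The sum on the right is at least the number of nuclei in $\{-2z+2<d<-z-2\}$.

By (A2), the balls of radius $D$ around these nuclei cover $\{-2z+2+D<d<-z-2-D\}$. For $z\ge4D+8$ this set has volume at least $cL^2z$. Thus the integral in (5.2) is at least $cL^2z-CL^2$, and it remains to choose $z_0$ large. ∎

## 6. Proof of Theorems 2.1 and 2.2

For $0<\varepsilon<\frac12\min(1,\delta)$, Hardy's inequality with a cutoff and (3.6) give
$$
\int_{B(R_k,\varepsilon)}\rho\le C\varepsilon^2\int_{B(R_k,1)}(\tau+\rho)\le C\varepsilon^2 .\tag{6.1}
$$
Let $0\le g_0\le1$ be smooth, zero at the nuclei, and equal to $1$ outside the balls $B(R_k,\varepsilon)$. We choose it so that its first and second derivatives are bounded in terms of $\varepsilon$ only.

### Proof of Theorem 2.1

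We first work under the assumptions of Section 5: $H_N$ has a ground state, $A\le1$ and $q\le1$. Let $z_0\le z\le\theta L/6$, and put
$$
\mathcal L=\{z<d<2z\},\qquad T_x=B(x,9z)\cap\{d<-1\}.
$$
The volume of $\mathcal L$ is comparable to $L^2z$.

Let $-3z<d(w)<-1$. Let $p\in\partial\Omega$ be a point nearest to $w$, and let $\nu$ be the outward unit normal of a supporting plane at $p$. The ball of radius $z/2$ around $p+\frac32z\nu$ lies in $\mathcal L\cap B(w,9z)$. By Fubini's theorem and Lemma 5.2,
$$
\frac1{|\mathcal L|}\int_{\mathcal L}\Big(\int_{T_x}\rho\Big)dx\ge\frac{cz^3}{|\mathcal L|}\int_{-3z<d<-1}\rho\ge c_2z^3,\tag{6.2}
$$
where $c_2>0$ does not depend on $z$.

For $x\in\mathcal L$, choose a smooth cutoff $0\le\zeta_x\le1$ that equals $1$ on $T_x$, is supported within distance $\frac23$ of $T_x$, and has universally bounded first and second derivatives. Put $g_x=g_0\zeta_x$. There are at most $Cz^3$ nuclei in $B(x,10z)$. By (6.1) and (6.2) we can therefore fix $\varepsilon$, independently of $z$, such that
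$$
\frac1{|\mathcal L|}\int_{\mathcal L}\Big(\int_{T_x}g_0\rho\Big)dx\ge\frac{c_2}2z^3 .
$$
By (3.6), $K(g_x)\le Cz^3$.

The support of $g_x$ lies in $\Omega\cap B(x,10z)$. Since $\Omega$ is convex, there is a unit vector $\nu$ with $(x-w)\cdot\nu\ge d(x)>z$ for all $w\in\Omega$. Hence Proposition 4.2 applies to $g_x$ with $t=t_0z^{-2}$, where $t_0>0$ is a small constant. Averaging (4.2) over $\mathcal L$, and decreasing $t_0$ if necessary, we get
$$
\frac1{|\mathcal L|}\int_{\mathcal L}u_z\ge\frac{ct_0-Ct_0^2}{z}\ge\frac{c'}{z}
$$
with $c'>0$. We compare this with Lemma 5.1, recalling that $u_z\ge0$ on $\{d\ge z\}$. The result is
$$
q+A\ \ge\ \frac{c_3}{z}-z^{-4/3},
$$
where $c_3>0$ does not depend on $z$.

Now fix $z\ge z_0$ with $z^{-1/3}\le c_3/2$, and set
$$
L_0=\frac{6z}\theta,\qquad c=\min\Big(\frac14,\frac{c_3}{2z}\Big).
$$
We have proved $q+A\ge c$, which is (2.1). This inequality is trivial if $A>1$ or $q>1$. So (2.1) holds for every $N\ge1$ for which $H_N$ has a ground state.

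For $N=0$, (2.1) holds because $E_1\le-\frac14$, by comparison with the hydrogen atom. Suppose it holds for some $N<Z+cL$. Then $E_{N+1}<E_N$, so $H_{N+1}$ has a ground state, and (2.1) holds for $N+1$. By induction, (2.1) holds for all $N<Z+cL$. For $N\ge Z+cL$ it follows from $E_{N+1}\le E_N$. ∎

### Proof of Theorem 2.2

By (A1), $ML^{-4}\le C$. Hence the cases $N=0$ and $A>1$ are covered by choosing $c$ small. Let $1\le N\le Z$ and $A\le1$. A ground state exists by Zhislin's theorem, so Sections 3 and 4 and the estimate (6.1) apply.

Let $\bar u(R)$ be the average of $u$ over the sphere $|x|=R\ge L$. By Newton's theorem,
$$
\bar u(R)\le0,\qquad R^2\bar u'(R)=Z-\int_{B(0,R)}\rho .
$$
Proposition 4.2 with $g=0$ gives $\bar u(2L)\ge-C$. Integrating $\bar u'$ from $2L$ to $3L$, we find
$$
\int_{B(0,3L)}\rho\ge Z-CL\ge\tfrac34M,
$$
provided the constant in the hypothesis $M\ge CL^{8/3}$ is large enough.

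Fix $\varepsilon$ so that the right side of (6.1) is at most $\frac14$. Let $g=g_0\zeta$, where $0\le\zeta\le1$ is a smooth cutoff on the scale $L$, equal to $1$ on $B(0,3L)$ and supported in $B(0,4L)$. Then
$$
\int g\rho\ge\frac M2,\qquad K(g)\le C(M+L)\le CM .
$$
For $|x|=5L$ we apply Proposition 4.2 with $z=L$, $\nu=x/|x|$ and $t=t_0L^{-2}$, where $t_0$ is a small constant. This gives
$$
u(x)+A+C_1L^{-4/3}\ge cML^{-4}.
$$
Averaging over $x$ and using $\bar u(5L)\le0$, we obtain $A\ge cML^{-4}-C_1L^{-4/3}$. If $M\ge2C_1c^{-1}L^{8/3}$, the right side is at least $\frac c2ML^{-4}$. ∎
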